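# Sampling lattice trees and polyominoes in polynomial time

Claude

*Autonomous unpublished manuscript*

**Abstract.** In his 2006 ICM lecture, Schramm asked for an efficient algorithm that samples lattice trees approximately uniformly. We give one. In every dimension, lattice trees and site animals (polyominoes) can be sampled exactly uniformly in expected polynomial time, and can be counted approximately in polynomial time. We also prove that their expected diameter is at most $n^{11/12+o(1)}$, which is partial progress on Schramm's companion question. The proofs adapt the cut-and-regraft method that Donderwinkel and Khanfir used for random trees with given degrees.

## 1. Introduction

Fix $d\ge2$. A *lattice tree* is a finite subgraph of the nearest-neighbour lattice $\mathbb Z^d$ that is a tree. A *site animal* is a finite connected set of vertices; for $d=2$ it is a polyomino. Size always means the number of vertices.

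Schramm [1, §2.5] considered a uniform lattice tree of size $n$ containing the origin of the square grid. His Problem 2.8 asks for the growth rate of its expected diameter and for its scaling limit. The next problem reads:

> **Problem 2.9.** Produce an efficient algorithm which samples lattice trees approximately uniformly, or prove that such an algorithm does not exist.

### Previous results

**Sampling and counting.** Janse van Rensburg and Madras [2] and Fredes and Marckert [3] constructed Markov chains with the uniform stationary law. The latter authors reported in 2021 that no real advances had been published on either of Schramm's problems. To my knowledge, none of these chains is known to mix in polynomial time, and no polynomial-time sampler or approximate counter is known for lattice trees or polyominoes.

The natural recursive method samples two halves, joins them and restarts on a collision. Its straightforward analysis loses a polynomial factor at each of $O(\log n)$ levels, giving only $n^{O(\log n)}$. For self-avoiding walks, Randall and Sinclair [4] gave algorithms that run in polynomial time subject to an unproved hypothesis.

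**Enumeration.** Let $h_n$ count the objects of size $n$ up to translation, and let $\lambda=\lim h_n^{1/n}$. Madras [5] proved $h_n\le Cn^{-(d-1)/d}\lambda^n$. The bound $h_n\ge\lambda^ne^{-C\log^2n}$ is due to Janse van Rensburg [6] for trees and to Bui [7] for polyominoes.

**Diameter.** In sufficiently high dimension, lattice trees have spatial scale $n^{1/4}$ [8]. In low dimensions I know of no earlier proof that the diameter is $o(n)$. For comparison, self-avoiding walk on $\mathbb Z^d$ has diameter $o(n)$ by Duminil-Copin and Hammond [9], recently improved to $n/\exp(c\log^*n)$ [10].

### New results

Each theorem holds both for lattice trees and for site animals. Constants depend only on $d$, and algorithms use fair random bits.

**Theorem 1 (sampling).** Consider the uniform law on objects of size $n$ containing the origin.

- (a) It can be sampled within total variation distance $\delta$ in worst-case time polynomial in $n$ and $\log(1/\delta)$.
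- (b) It can be sampled exactly in expected time polynomial in $n$.

**Theorem 2 (counting).** Let $0<\varepsilon\le1/2$. There are randomized algorithms that, with probability at least $3/4$, compute

- (a) $h_n$ within relative error $\varepsilon$, in time polynomial in $n$ and $1/\varepsilon$;
- (b) $\lambda$ within error $\varepsilon$, in time polynomial in $1/\varepsilon$.

For polyominoes, $\lambda$ is Klarner's constant.

**Theorem 3 (diameter).** Let $D_n$ and $D_n^{\rm gr}$ be the $\ell^\infty$ diameter and the graph diameter of a uniform object of size $n\ge2$. For all integers $\ell\ge1$,
$$\mathbb P(D_n\ge\ell)\le \exp\Big(C\log^2n-c\,\frac{\ell^{12}}{n^{11}}\Big),\qquad 
\mathbb P(D^{\rm gr}_n\ge\ell)\le \exp\Big(C\log^2n-c\,\frac{\ell^{23}}{n^{22}}\Big).$$
In particular, $\mathbb ED_n=O(n^{11/12}\log^{1/6}n)$ and $\mathbb ED_n^{\rm gr}=O(n^{22/23}\log^{2/23}n)$.

Theorem 1 settles Problem 2.9, with "efficient" read as polynomial time. The degree of the polynomial is large and has not been optimized. Theorem 3 does not settle Problem 2.8, since simulations suggest that the planar exponent is about $0.64$.

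### Method and credits

Donderwinkel and Khanfir [11] bound the product of the height and width of a random tree. Their guiding principle is that disjoint subtrees must share the total mass. In [11, §3] they show that a random tree does not look like a line, by cutting off a subtree, regrafting elsewhere, and comparing the numbers of images and preimages.

On the lattice, self-avoidance prevents us from replacing a subtree in place, but there is always room to graft on the outside of a tree. This gives two things.

1. Prescribed subtrees are jointly unlikely to occur (Lemma 4). This yields Theorems 1 and 2.
2. Because the subtrees along a long spine share the mass, the spine can be cut at many points that are easy to identify afterwards. The parts can then be regrafted in many ways. This yields Theorem 3.

The thinned sample pools of Section 4 follow the algorithm of Meel and de Colnet [12] for context-free languages. In that setting sub-derivations can be exchanged freely, which fails here, and Lemma 4 is the substitute. Conditioning a pool on the current state is the idea of conditional sequential Monte Carlo [13]. The passage to exact sampling follows Göbel, Liu, Manurangsi and Pappik [14]. All the results we need are proved below.

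## 2. A common setting

Order the edges of $\mathbb Z^d$ lexicographically by their midpoints. Identify each site animal with the minimal spanning tree of its induced subgraph for this order. A lattice tree $T$ arises in this way exactly when every lattice edge $xy\notin T$ with $x,y\in T$ is larger than all edges of the path in $T$ from $x$ to $y$. This condition is translation invariant and passes to subtrees.

Let $\mathcal H$ be either the family of all lattice trees or the family of these spanning trees. In both cases $\mathcal H$ is closed under translations and under taking subtrees. It contains the straight paths, and membership can be tested in polynomial time. The graph diameter of an animal is at most that of its spanning tree, so it suffices to prove the theorems for $\mathcal H$.

A *shape* is a translation class in $\mathcal H$. There are $h_n$ shapes of size $n$, and we put $h_0=1$. Let $\mathcal R_n$ be the set of trees in $\mathcal H$ of size $n$ that contain $0$, rooted at $0$. Then $r_n:=|\mathcal R_n|=nh_n$, and
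$$h_ah_b\le h_{a+b},\qquad h_n\le 2dn\,h_{n-1},\qquad r_n\le(2d)^{2n}.\tag{1}$$

The first inequality is Klarner's concatenation argument [15]. Graft the second object so that its lexicographically smallest vertex is $x+e_1$, where $x$ is the largest vertex of the first. The first object is recovered from the $a$ smallest vertices of the result. The second inequality follows by deleting a leaf, and the third by walking around the tree.

Thus $h_n$ is nondecreasing. By Fekete's lemma, $\lambda$ exists and $h_n\le\lambda^n$.

## 3. Prescribed pieces are unlikely

Fix an order on the $2d$ unit vectors. It orders the children of each vertex of a rooted lattice tree, and so defines a depth-first order, with parents before children.

An *indexed tree* is a pair $(I,T)$, where $I$ is an interval of $m$ integers and $T\in\mathcal R_m$. We label the vertices of $T$ by the elements of $I$ in depth-first order.

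Suppose $m\ge2$, and let $x$ be the last child of the root. Deleting the edge $\{0,x\}$ leaves two trees $T'$ and $x+T''$, with $T'\in\mathcal R_k$ and $T''\in\mathcal R_{m-k}$ for some $k$. They carry the first $k$ labels $I'$ and the remaining labels $I''$, respectively. Call $(I',T')$ and $(I'',T'')$ the *halves* of $(I,T)$.

The *pieces* of $(I,T)$ are defined recursively. If $m=1$ there are none. Otherwise they are $(I,T)$ itself and the pieces of its halves. There are $m-1$ pieces. Either two pieces have disjoint intervals, or one is a piece of the other. Induction on $m$ also gives:

> (∗) Let $(J,S)$ be a piece of $(I,T)$, and let $v$ be the vertex labelled $\min J$. The vertices labelled by $J$ span the subtree $v+S$. This subtree consists of $v$, some children of $v$, and all descendants of those children.

**Lemma 4 (cut and regraft).** Let $|I|=m$. Let $(J_1,S_1),\dots,(J_j,S_j)$ be indexed trees, where the $J_i$ are disjoint subintervals of $I$ of lengths $s_i\ge2$. The number of $T\in\mathcal R_m$ for which all of them are pieces of $(I,T)$ is at most
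$$r_m\Big/\prod_{i=1}^jh_{s_i-1}.$$

*Proof.* Given such a $T$, delete the vertices whose labels lie in $\bigcup_i(J_i\setminus\{\min J_i\})$. By (∗), the deleted set is closed under taking descendants. It does not contain the root. What remains is therefore a tree $T^\circ\in\mathcal R_{m^\circ}$, where $m^\circ=m-\sum_i(s_i-1)$.

The depth-first order of $T^\circ$ is the restriction of that of $T$, and the set of surviving labels does not depend on $T$. So $T^\circ$ determines the vertex $v_i$ labelled $\min J_i$. Hence it determines $T=T^\circ\cup\bigcup_i(v_i+S_i)$. The number of trees in question is thus at most $r_{m^\circ}$.

Now regraft the deleted mass on the outside, as arbitrary shapes of sizes $s_i-1$. By (1),
$$r_{m^\circ}\prod_ih_{s_i-1}\le m^\circ h_m\le r_m.\qquad\square$$

## 4. Random pools

Write $[n]=\{1,\dots,n\}$. A *schedule* is a sequence $p_1=1,p_2,\dots,p_n$ in $\{1,\frac12,\frac14,\dots\}$ such that
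$$p_m\le p_kp_{m-k}\qquad(1\le k<m\le n).$$

To each indexed tree $(I,T)$ with $I\subseteq[n]$ and $m=|I|\ge2$, attach an independent coin with success probability $p_m/(p_kp_{m-k})$. Here $k$ is the size of the first half of $(I,T)$. Define the *pool*
$$P_I=\{T\in\mathcal R_{|I|}:\text{ the coins of all pieces of }(I,T)\text{ succeed}\}.$$
The success probabilities telescope, so
$$\mathbb P(T\in P_I)=p_{|I|}\qquad\text{for every }T\in\mathcal R_{|I|}.\tag{2}$$

**Computing the pools.** Process the intervals by increasing length. If $|I|=1$, the pool contains just the one-vertex tree. Otherwise, run through

- all splittings of $I$ into a nonempty initial interval $I'$ and a nonempty final interval $I''$;
- all $A\in P_{I'}$ and $B\in P_{I''}$;
- all unit vectors $x$ that come after every child of the root of $A$.

Check that $A$ and $x+B$ are vertex-disjoint and that joining them by the edge $\{0,x\}$ gives a tree $T\in\mathcal H$. If so, toss the coin of $(I,T)$, and put $T$ in $P_I$ if it succeeds. Each $T$ is examined at most once, and it is examined exactly when both its halves are in their pools.

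Say that there is an *overflow* if some pool has more than $M$ elements. If we stop at the first overflow, the running time is polynomial in $n$, $M$ and $\log(1/p_n)$.

Conditioning on $T\in P_{[n]}$ amounts to declaring the $n-1$ coins of its pieces successful. So the conditioned pools can be computed in the same way.

For $N\ge1$, call a schedule *$N$-good* if
$$\min(1,N/h_{m-1})\le p_m\le 8N/h_{m-1}\qquad(1\le m\le n).$$

**Lemma 5.** Suppose the schedule is $N$-good. Let $q\ge0$ and $T_1,\dots,T_q\in\mathcal R_n$. For every interval $I\subseteq[n]$ of length $m$,
$$\mathbb E\big[\,|P_I|\ \big|\ T_1,\dots,T_q\in P_{[n]}\big]\le p_mr_m\,e^{qn/N}.$$

*Proof.* Let $\mathcal F$ be the set of all pieces of the $([n],T_i)$. These are the coins forced by the conditioning. We have $|\mathcal F|\le qn$, and every piece of a member of $\mathcal F$ is in $\mathcal F$.

Fix $T\in\mathcal R_m$, and consider the maximal pieces of $(I,T)$ among those lying in $\mathcal F$. Their intervals are disjoint; let $s_1,\dots,s_j$ be their lengths. The forced coins of $(I,T)$ are exactly the coins of the pieces of these maximal pieces. By telescoping, the conditional probability that $T\in P_I$ is therefore
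$$p_m\big/\textstyle\prod_ip_{s_i}.$$

Factors with $p_{s_i}=1$ can be dropped. Let $\mathcal F^*$ be the set of $(J,S)\in\mathcal F$ with $p_{|J|}<1$. For these, goodness gives $p_{|J|}h_{|J|-1}\ge N$. The conditional probability is at most
$$p_m\sum_{G}\mathbf 1\{\text{all members of $G$ are pieces of }(I,T)\}\prod_{(J,S)\in G}\frac1{p_{|J|}},$$
where $G$ ranges over the subsets of $\mathcal F^*$ whose intervals are disjoint and contained in $I$.

Sum over $T$ and apply Lemma 4 to each $G$. The conditional expectation is at most
$$p_mr_m\sum_G\prod_{(J,S)\in G}\frac1{p_{|J|}h_{|J|-1}}\le p_mr_m\Big(1+\frac1N\Big)^{qn}.\qquad\square$$

We record two consequences for an $N$-good schedule with $N\ge4n$. First, by (2),
$$\mathbb E|P_{[n]}|^2=\sum_Tp_n\,\mathbb E\big[\,|P_{[n]}|\ \big|\ T\in P_{[n]}\big].$$
So the case $q=1$ gives
$$\mathbb E|P_{[n]}|=p_nr_n,\qquad \frac{\operatorname{Var}|P_{[n]}|}{(p_nr_n)^2}\le e^{n/N}-1\le\frac{2n}N.\tag{3}$$

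Second, $p_mr_m\le8Nm\,h_m/h_{m-1}\le16dNn^2$ by (1), and there are at most $n^2$ intervals. For $q\le2$, Markov's inequality gives
$$\mathbb P\big(\text{overflow}\ \big|\ T_1,\dots,T_q\in P_{[n]}\big)\le\frac{32dNn^4}M.\tag{4}$$

## 5. The algorithms

### Proof of Theorem 2(a)

Let $N=\lceil16n^2/\varepsilon^2\rceil$, and let $M$ be the least power of $2$ that is at least $256dNn^5$. Set $p_1=1$. For $m=1,\dots,n$, do the following.

1. Generate fresh pools on $[m]$ with the schedule $p_1,\dots,p_m$.
2. If there is an overflow or $P_{[m]}$ is empty, set $\hat h_m=1$. Otherwise set $\hat h_m=|P_{[m]}|/(mp_m)$.
3. Let $y_m$ be the least number of the form $2^i$, $i\in\mathbb Z$, that is at least $2N/\hat h_m$. Set
$$p_{m+1}=\min\Big(y_m,\ \min_{1\le k\le m}p_kp_{m+1-k}\Big).$$

This always produces a schedule. Since $\hat h_m\le M/p_m$, we have $y_m\ge p_m/M$, and induction gives $p_m\ge M^{1-m}$. So the worst-case running time is polynomial in $n$ and $1/\varepsilon$.

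Suppose that $p_1,\dots,p_m$ is $N$-good, as it is for $m=1$. By (4), an overflow in round $m$ has probability at most $1/(8n)$. By (3) and Chebyshev's inequality, the probability that $|P_{[m]}|$ differs from $mp_mh_m$ by more than a fraction $\varepsilon$ is also at most $1/(8n)$.

Outside these two events, $|\hat h_m-h_m|\le\varepsilon h_m$, and hence
$$N/h_m\le y_m\le8N/h_m.$$
For $a,b\ge1$ we have $\min(1,N/a)\min(1,N/b)\ge\min(1,N/(ab))$. Since $h_{k-1}h_{m-k}\le h_m$, it follows that
$$p_kp_{m+1-k}\ge\min(1,N/h_m)\qquad(1\le k\le m).$$
Thus $p_1,\dots,p_{m+1}$ is $N$-good.

A union bound over the $n$ rounds shows that, with probability at least $3/4$, the schedule is $N$-good and $|\hat h_n-h_n|\le\varepsilon h_n$. $\square$

### Proof of Theorem 1(a)

Take $\varepsilon=1/2$ above. Define a Markov chain on $\mathcal R_n$ whose step from $T$ is as follows.

1. Compute a fresh schedule by the preceding algorithm.
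2. Generate the pools on $[n]$ conditioned on $T\in P_{[n]}$. If there is an overflow, stay at $T$.
3. Otherwise choose $i\in[M]$ uniformly. Move to the $i$th element of $P_{[n]}$ if it exists, and stay at $T$ if it does not.

A step takes polynomial time in the worst case. Given the schedule, put
$$Q(T_1,T_2)=\frac{\mathbb P(T_1,T_2\in P_{[n]},\ \text{no overflow})}{Mp_n}.$$
The probability of moving from $T_1$ to $T_2$ equals $Q(T_1,T_2)$ if $T_1\ne T_2$, and is at least $Q(T_1,T_2)$ if $T_1=T_2$. The function $Q$ is symmetric for every schedule, good or not. Hence the transition matrix $K$ of the chain is symmetric.

We always have $\mathbb P(T_1,T_2\in P_{[n]})\ge p_n^2$, since a shared coin needs to succeed only once. For a good schedule we also have $p_n\ge1/r_n$, and (4) applies with $q=2$. Therefore, for all $T_1,T_2$,
$$K(T_1,T_2)\ge\frac34\cdot\frac78\cdot\frac1{Mr_n}\ge\frac{\gamma}{r_n},\qquad\text{where }\gamma=\frac1{2M}.$$

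Let $U$ be the matrix with all entries $1/r_n$. Then $K=\gamma U+(1-\gamma)K_0$ with $K_0$ doubly stochastic. Since $UK_0=K_0U=U^2=U$,
$$K^t=(1-\eta)U+\eta K_0^t,\qquad \eta=(1-\gamma)^t\le e^{-t/(2M)}.\tag{5}$$
Start from a straight path $T_0$ and run $t=\lceil2M\log(1/\delta)\rceil$ steps. By (5), the result is within $\delta$ of uniform. $\square$

### Proof of Theorem 1(b)

Run $t$ steps from $T_0$, and accept the resulting tree $T$ with probability
$$\alpha(T)=\frac{1-\eta}{r_nK^t(T_0,T)}.$$
If it is rejected, start again. By (5), $1-r_n\eta\le\alpha(T)\le1$. A trial outputs each tree with the same probability $(1-\eta)/r_n$, so the final output is exactly uniform.

It remains to implement the acceptance step. One step of the chain uses at most polynomially many random bits. By enumerating all states and all bit strings, we can compute $K$ exactly in time $2^{\mathrm{poly}(n)}$. So there is an integer-valued polynomial $B=B(n)\ge1$, independent of $t$, such that $r_n\le2^B$ and the rational number $\alpha(T)$ can be computed in time $2^Bt^{O(1)}$.

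Take $t=4MB$. Then $r_n\eta\le2^{-B}$. We accept when $\xi\le\alpha(T)$, where $\xi$ is uniform on $[0,1]$ and is revealed bit by bit.

Unless the first $B$ bits of $\xi$ are all ones, we have $\xi\le1-2^{-B}\le\alpha(T)$, and we accept without computing $\alpha(T)$. In the remaining case, which has probability $2^{-B}$, we compute $\alpha(T)$ and finish the comparison using $O(1)$ further bits in expectation.

Each trial therefore takes expected polynomial time, and it succeeds with probability $1-\eta\ge1/2$. $\square$

## 6. Two enumeration bounds

The next two lemmas are versions of the results of [6, 7] and of [5], respectively. We include proofs to cover both models in the form we need.

Recall that every finite tree has a *centroid*: a vertex whose removal leaves components with at most half of the vertices each.

**Lemma 6.** For $n\ge2$, we have $h_n\ge\lambda^ne^{-C\log^2n}$.

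*Proof.* Cut off the largest branch at a centroid. This splits a tree of size $n\ge2$ into two parts, each of size at least $n/(4d)$. The tree's shape is determined by the shapes of the parts, a vertex in each, and a direction. Hence
$$h_n\le2dn^3\max_kh_kh_{n-k},$$
where the maximum is over $k$ with $k,n-k\ge n/(4d)$. It follows that $b_n=(4d)^7n^3h_n\lambda^{-n}$ satisfies $b_n\le\max_kb_kb_{n-k}$.

For every integer $x\ge1$, some integer $m\in[x/(4d),x]$ has $b_m\ge1$. Otherwise $b_m\le e^{-\beta m}$ on this range for some $\beta>0$. By induction the same would hold for all larger $m$, contradicting $h_m^{1/m}\to\lambda$.

Subtracting such integers greedily writes $n$ as a sum of $j=O(\log n)$ of them. By (1), $h_n\ge\lambda^n((4d)^7n^3)^{-j}$. $\square$

**Proof of Theorem 2(b).** Suppose $\hat h_n$ is within relative error $1/2$ of $h_n$. Lemma 6 and $h_n\le\lambda^n$ give $|\hat h_n^{1/n}-\lambda|=O(\log^2n/n)$. Apply part (a) with $n=\lceil C/\varepsilon^2\rceil$ for a sufficiently large constant $C$. $\square$

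Let $\pi_i$ be the projection that deletes the $i$th coordinate. Define the *shadow* of a tree $A$ by
$$\sigma(A)=\max(|\pi_1A|,|\pi_2A|),$$
where the projections are applied to its vertex set. A vertex is determined by its two projections, so $\sigma(A)\ge\sqrt{|A|}$. Also, $\sigma(A)$ is at least the number of values that any one coordinate takes on $A$.

**Lemma 7.** For $\rho\ge1$, the number $g_m$ of shapes of size $m$ with shadow at least $\rho$ is at most $2\lambda^{m+1}/\rho$.

*Proof.* In the animal model, work with the animals and their induced graphs.

Take two such shapes $A$ and $B$, fix a vertex $b$ of $B$, and choose $i$ with $|\pi_iA|\ge\rho$. At least $\rho$ lattice lines in direction $i$ meet $A$. For each of them, place $B$ far away with $b$ on that line. Slide it towards $A$ in unit steps until the $\ell^1$ distance between the vertex sets first equals $2$. Add a vertex $z$ adjacent to both. In the tree model, join $z$ to each of $A$ and $B$ by one edge.

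The result has size $2m+1$ and shadow at least $\rho$. Removing $z$ leaves two components of size $m$, whereas removing any other vertex leaves a component of size at least $m+1$. So the result determines $A$, $B$ and their relative position, up to exchanging $A$ and $B$. Thus $g_{2m+1}\ge\rho g_m^2/2$.

With $u_m=\rho g_m/2$, this reads $u_m^2\le u_{2m+1}$. Iterating gives $u_m^{2^j}\le\rho\lambda^{2^j(m+1)}$. Letting $j\to\infty$ gives $u_m\le\lambda^{m+1}$. $\square$

## 7. A lattice tree does not look like a line

We will cut a long spine at many edges and gain the factor in Lemma 7 from the parts. To undo the cuts we must find their endpoints again. The next two lemmas show that the cuts can be chosen so that there are few candidates.

### Tips

Let $\varphi(x)=1+(x-1)^2$. For $x\ge1$ we have $\max(1,x^2/2)\le\varphi(x)\le x^2$.

Let $v,u$ be vertices of a finite tree $S$, and let $v=u_1,\dots,u_k=u$ be the path between them. Root $S$ at $u$. Let $s_j$ be the number of descendants of $u_j$, including $u_j$ itself, and put $s_0=1$. Define
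$$\Phi_S(v,u)=\prod_{j=1}^k\varphi(s_j/s_{j-1}).$$
Call $v$ an *$L$-tip* of $S$ if $\Phi_S(v,u)\le L$ for some $u$.

**Lemma 8.** Every finite tree has at most $8L$ $L$-tips.

*Proof.* We first prove the Kraft-type inequality
$$\sum_v\frac1{\Phi_S(v,u)}\le1\tag{6}$$
by induction on $s=|S|$. Let $a_1,\dots,a_j$ be the sizes of the subtrees at the children of $u$, and let $a_0=1$. The vertex $u$ contributes $1/\varphi(s/a_0)$. By induction, the $i$th subtree contributes at most $1/\varphi(s/a_i)$. Since $s=\sum_la_l$,
$$\frac1{\varphi(s/a_i)}=\frac{a_i^2}{a_i^2+(s-a_i)^2}\le\frac{a_i^2}{\sum_la_l^2}.$$
Summing over $i$ proves (6).

Now let $o$ be a centroid. We claim that $\Phi_S(v,o)\le8\Phi_S(v,u)$ for all $u,v$. Let $u_j$ be the last common vertex of the paths from $v$ to $u$ and from $v$ to $o$. The first $j-1$ factors of the two products agree. The remaining factors of $\Phi_S(v,o)$ have product at most $(s/s_{j-1})^2$.

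When $S$ is rooted at $u$, the non-descendants of $u_j$ form an empty or connected set that avoids $o$. Hence $s_j\ge s/2$. So the $j$th factor of $\Phi_S(v,u)$ is at least $(s/s_{j-1})^2/8$, which proves the claim.

Every $L$-tip $v$ therefore has $\Phi_S(v,o)\le8L$. Apply (6) with $u=o$. $\square$

### Sharing the mass along a spine

The following is a discrete relative of the classical exponential integrability of the Marcinkiewicz integral.

**Lemma 9.** Let $w_1,\dots,w_m$ be positive integers, and put $s_{i,j}=w_i+\dots+w_j$. Define
$$F_i=\varphi(w_i)\prod_{j=i+1}^m\varphi(s_{i,j}/s_{i,j-1}).$$
Then $\sum_{i=1}^mF_i^{1/5}\le12\,s_{1,m}$.

*Proof.* The function $\psi(x)=(1+x^{-2})^{1/5}$ is decreasing on $(0,\infty)$. Integrating by parts and substituting $y=1/x$ gives
$$\int_0^\infty(\psi(x)-1)\,dx=\frac25\int_0^\infty\frac{dy}{(1+y^2)^{4/5}}=\frac{\Gamma(1/2)\Gamma(3/10)}{5\,\Gamma(4/5)}=0.910\ldots<\frac{11}{12}.$$

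Put $f_{i,j}=w_i\prod_{l=i+1}^j\psi(s_{i,l-1}/w_l)$. Since $\varphi(w_i)^{1/5}\le w_i$, we have $F_i^{1/5}\le f_{i,m}$. It therefore suffices to prove, by induction on $j$, that
$$\sum_{i=a}^jf_{i,j}\le12\,s_{a,j}\qquad\text{for all }a\le j.\tag{7}$$

The case $a=j$ is clear. Assume (7) for $j$, let $a\le j$, and write $w=w_{j+1}$. The numbers $\psi(s_{i,j}/w)$ are positive and increase with $i$. Summation by parts, using (7) for every tail sum, gives
$$\sum_{i=a}^jf_{i,j+1}=\sum_{i=a}^jf_{i,j}\,\psi(s_{i,j}/w)\le12\sum_{i=a}^jw_i\,\psi(s_{i,j}/w).$$
Since $\psi$ is decreasing, the right side is at most
$$12\int_0^{s_{a,j}}\psi(y/w)\,dy\le12\,s_{a,j}+11w.$$
Adding $f_{j+1,j+1}=w$ proves (7) for $j+1$. $\square$

### Proof of Theorem 3

We may assume $\ell\le n$. We treat the two diameters together, using a parameter $\theta$. Let $Z$ be the number of shapes of size $n$ whose diameter, in the relevant sense, is at least $\ell$. In each such shape, fix a path $v_0,\dots,v_m$ with $\ell$ *marked* edges as follows.

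- For the graph diameter, take a path with $\ell$ edges and mark them all. Set $\theta=1/2$.
- For the $\ell^\infty$ diameter, take a path along which some coordinate increases by at least $\ell$. For $y=1,\dots,\ell$, mark the edge by which that coordinate first reaches its initial value plus $y$. Set $\theta=1$.

In both cases, a subtree containing $R$ marked edges has shadow at least $R^\theta$.

**Good edges.** Let $w_i$ be the size of the component of $v_i$ after the edges of the path are deleted, so that $\sum_iw_i=n$. For the edge $v_{i-1}v_i$, let $F_i^+$ be the product in Lemma 9 formed from $w_i,w_{i+1},\dots,w_m$. Let $F_i^-$ be the product formed from $w_{i-1},w_{i-2},\dots,w_0$.

Put $L=(48n/\ell)^5$. Call a marked edge *good* if both its products are at most $L$. By Lemma 9, at most $\ell/4$ edges have $F_i^+>L$, and at most $\ell/4$ have $F_i^->L$. So there are at least $\ell/2$ good edges.

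**Cutting.** Let $R$ be an integer with $1\le R\le\ell/4$, and put $k=\lfloor\ell/(4R)\rfloor\ge\ell/(8R)$. Split the first $2kR$ good edges into $2k$ consecutive groups of $R$ edges. Delete one edge from each odd-numbered group. There are $R^k$ ways to do this.

Each choice leaves subtrees $S_0,\dots,S_k\in\mathcal H$, in order along the path, with two properties.

- Each of $S_1,\dots,S_{k-1}$ contains a whole even-numbered group, and so has shadow at least $R^\theta$.
- Each endpoint of a deleted edge is an $L$-tip of its subtree. Indeed, suppose $v_{i-1}v_i$ is deleted and the subtree $S$ meets the path in $v_i,\dots,v_j$. Then $\Phi_S(v_i,v_j)$ is a subproduct of $F_i^+$, whose factors are all at least $1$. The argument for $v_{i-1}$ uses $F_i^-$ in the same way.

**Counting.** The original shape and the choice of deleted edges are determined by the following data.

- The sizes of the $S_i$. There are at most $\binom nk\le(en/k)^k$ possibilities.
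- Their shapes. Given the sizes, Lemma 7 and $h_j\le\lambda^j$ leave at most $\lambda^n(2\lambda R^{-\theta})^{k-1}$ possibilities.
- The two endpoints and the direction of each deleted edge. Given the shapes, Lemma 8 leaves at most $(2d(8L)^2)^k$ possibilities.

Hence
$$ZR^k\le(en/k)^k\,\lambda^n\,(2\lambda R^{-\theta})^{k-1}\,(128dL^2)^k.$$
Using $kR\ge\ell/8$ and $R^\theta\le n$, we obtain, for a constant $C_1\ge1$,
$$Z\le n\lambda^n\big(C_1(n/\ell)^{11}R^{-\theta}\big)^k.$$

Now choose $R=\lceil(eC_1(n/\ell)^{11})^{1/\theta}\rceil$. If $R\le\ell/4$, then Lemma 6 gives
$$\frac Z{h_n}\le n\exp\Big(C\log^2n-\frac\ell{8R}\Big).$$
If $R>\ell/4$, the right side exceeds $1$, so the inequality still holds.

Finally, $\ell/R\ge c\,\ell\,(\ell/n)^{11/\theta}$. Taking $\theta=1$ and $\theta=1/2$ gives the two tail bounds. Both diameters are at most $n$, so the bounds on the expectations follow. $\square$
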